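\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\err}{err}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Edge scaling limit of the solid-on-solid crystal]{Edge scaling limit of the solid-on-solid\\ and discrete Gaussian crystals}
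\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $(2+1)$-dimensional solid-on-solid model, the discrete Gaussian model, and every other integer-valued surface with an even convex gradient potential, at a fixed low temperature. The surface descends by order $W$ across a strip of width $W$ under a volume penalty $1/W$, and forms a flat facet. We prove that the level lines bordering the facet, scaled by $W^{1/3}$ across the edge and $W^{2/3}$ along it, converge to the Airy line ensemble. In particular, the facet boundary has GUE Tracy--Widom fluctuations.

These models have no known exact solution. In place of exact formulas we use two inequalities, which compare the crystal to one with a step removed or added. Both are asymptotically sharp, and together with the strong characterization of the Airy line ensemble they determine the limit.
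\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}

At low temperature, a crystal in equilibrium has flat facets joined by rounded regions. A rounded region is a staircase of atomic steps, which thin out near the facet. Pokrovsky--Talapov \cite{PT} described such sparse lines as free fermions in 1979. Ferrari--Pr\"ahofer--Spohn \cite{FPS} later predicted that, for any short-range interaction, the last step of a crystal of size $W$ fluctuates by $W^{1/3}$ over distances $W^{2/3}$ and converges to the Airy process. This process, and the Airy line ensemble of which it is the top curve \cite{PS,CH}, also govern growth in the Kardar--Parisi--Zhang class.

The prediction has been confirmed in solvable cases. The first were determinantal, such as the crystal corner of Ferrari--Spohn \cite{FSp} and the Aztec diamond, treated by Johansson \cite{Joh}. A route beyond these was opened by Aggarwal--Huang \cite{AH}, who characterized the Airy line ensemble by its Gibbs property and the parabolic decay of its top curve. Aggarwal--Corwin--Hegde \cite{ACH} used this in their work on the colored asymmetric simple exclusion process and stochastic six-vertex model. They showed that a discrete Gibbs property and one-point information on the top curve together give the full edge limit. For alternating sign matrices, Tracy--Widom and Airy line ensemble limits were recently obtained by Li \cite{Li} and Liao \cite{Liao}, and the domain-wall six-vertex model with $a,b\le c$ is treated in \cite{6V}. All of these models have exact formulas that locate the top curve.

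Without such formulas much less is known. For a fixed number of ordered random walks with an area tilt, Ioffe--Velenik--Wachtel \cite{IVW} proved convergence to Dyson Ferrari--Spohn diffusions. Ferrari--Shlosman \cite{FSh} and Dimitrov--Serio \cite{DS} then sent the number of these diffusions to infinity and found Airy limits. For the discrete Gaussian surface above a floor, Chen--Lubetzky \cite{CL} showed that the top level lines converge to Ferrari--Spohn diffusions. In a macroscopic crystal, however, the last step rests on order $W$ others at bounded average spacing. The steps have overhangs and interact through the terraces between them. Locating the last one to precision $W^{1/3}$ would seem to require a fine understanding of this dense region, which is not available.

In this paper we prove the prediction for the solid-on-solid model and its relatives, by an argument that does not analyze the dense region.

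\subsection{Sample result}

Let $\phi:\{0,\dots,W\}\times\Z\to\Z$ have boundary values $\phi(0,\cdot)=N$ and $\phi(W,\cdot)=0$. The solid-on-solid (SOS) model with volume penalty $1/W$ gives $\phi$ the formal weight
\[
\exp\Big(-\beta\sum_{u\sim v}|\phi(u)-\phi(v)|-\frac1W\sum_v\phi(v)\Big).
\]
The penalty pushes the $N$ steps to the left and leaves a facet at height $0$ on the right. Let $L_k(t)$ be the largest $x$ such that $(x,t)$ is joined to the left boundary by a nearest-neighbor path on which $\phi\ge k$. Thus $L_1$ is the facet boundary.

\begin{theorem}[Theorem~\ref{t.main}, SOS case]\label{t.sample}
Fix $\beta$ sufficiently large and $\rho>0$, and let $N=\lfloor\rho W\rfloor$. There are $\sigma=\sigma(\beta)>0$ and deterministic numbers $x_*=x_*(W)$ of order $W$ such that
\[
(k,t)\mapsto \sigma^{-1}W^{-1/3}\Big(L_k\big(\sigma^{-1}W^{2/3}t\big)-x_*\Big)
\]
converges weakly as $W\to\infty$, uniformly on compact sets, to the stationary Airy line ensemble. In particular, $\sigma^{-1}W^{-1/3}(L_1(0)-x_*)$ converges to the GUE Tracy--Widom distribution.
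\end{theorem}

The temperature and the mean slope $\rho$ stay fixed as $W\to\infty$. The general result allows any even convex gradient potential. Its scope is limited in two ways: the temperature is low, and the crystal is translation invariant along an edge parallel to a lattice axis. We do not treat curved facet boundaries or the three-dimensional Ising model.

\subsection{Proof outline}

As in \cite{CH,ACH}, we prove tightness and the Brownian Gibbs property of subsequential limits. We then apply \cite{AH}, as is done in \cite{ACH}. What we must supply is a replacement for the one-point input.

\subsubsection{Removing and adding a step}
The free energy per row is convex in $N$. So there is a chemical potential $\mu$ for which neither removing nor adding steps is profitable. An isolated step at position $x$ costs $\tau+x/W$ per row, where $\tau$ is the step free energy. We define $x_*$ by $\tau+x_*/W=\mu$. If $L_1$ stayed far to the right of $x_*$, removing it would be profitable. If it stayed far to the left, we could profitably insert a new step on the facet.

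These comparisons concern infinitely long steps. Reflection positivity, in the form of the chessboard estimate \cite{FILS}, turns them into bounds on a single window of length $W^{2/3}$. The removal bound (Proposition~\ref{p.remove}) dominates the top $k$ lines by $k$ independent Brownian motions. The addition bound (Proposition~\ref{p.add}) keeps them from escaping to the left.

Removing the outermost particle is the idea behind the Schr\"odinger inequalities of \cite{HO}, and probing a frozen boundary with an extra path is the idea behind the tangent method \cite{CS}. St\'ephan \cite{Ste} gave physical arguments for free-fermion edges in interacting quantum ground states.

\subsubsection{Interactions between steps}
Summing out the small islands on the terraces produces an interaction between steps with no definite sign; see \cite{IST}. We avoid it using the four functions theorem \cite{AD}. Taking the maximum and minimum of the crystal with an independent flat surface splits off one step, and this can only increase the partition function. Correlation inequalities were applied to steps in \cite{BEF}, and comparisons of two surfaces are central in \cite{She}. After this splitting we only need the classical renewal description of an isolated step \cite{DKS,IST}.

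\subsubsection{Identifying the limit}
By \cite{AH}, any subsequential limit is the Airy line ensemble plus an independent shift $\mathfrak c$. On a window of rescaled length $2T$, both of our bounds are attained by the Airy line ensemble up to powers of $T$. A shift changes them by factors $e^{\pm2T\mathfrak c}$. Hence removal gives $\mathfrak c\le0$ and addition gives $\mathfrak c\ge0$.

\subsection*{Notation}
We write $\eps=1/W$ and $r=\lfloor W^{1/20}\rfloor$. A \emph{row} is a set of sites with a fixed time coordinate $t$, and a \emph{slab} of length $n$ consists of $n+1$ consecutive rows. Constants $C,c$ do not depend on $W$, while $C_W,c_W$ may; none depends on the length of the cylinders used below. Terms $o(1)$ refer to $W\to\infty$ and are uniform in that length. The letter $B$ denotes Brownian motion of rate two, and $\osc f=\max f-\min f$.

\subsection*{Organization of paper}
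Section~\ref{s.models} states the results and Section~\ref{s.tools} sets up the tools. Section~\ref{s.conv} states four ingredients and deduces the theorems. The ingredients are proved in Sections~\ref{s.reg}--\ref{s.gibbs}. Appendix~\ref{s.airy} contains an estimate for the Airy process.

\section{Models and statements of results}\label{s.models}

\subsection{The Airy line ensemble}

The stationary Airy line ensemble $\cA=(\cA_1>\cA_2>\cdots)$ is the family of continuous curves that is determinantal with the extended Airy kernel \cite{PS,CH}. The variable $\cA_1(0)$ has the GUE Tracy--Widom law. For $s\ge1$ it satisfies \cite{BBD}
\begin{equation}\label{e.tails}
\P(\cA_1(0)>s)\ge cs^{-3/2}e^{-\frac43s^{3/2}},\qquad \P(\cA_1(0)<-s)\le Ce^{-cs^3}.
\end{equation}

A sequence of ordered continuous curves has the \emph{Brownian Gibbs property} if the following holds. Given everything else, any finitely many consecutive curves on a compact interval are independent rate two Brownian bridges, conditioned to avoid each other and the neighboring curves. It has the \emph{tilted} Gibbs property if the same holds with each bridge reweighted by $\exp(-\int B)$. By the Cameron--Martin formula, $\cL$ has the tilted Gibbs property exactly when $(\cL_k(t)-t^2)_k$ has the Brownian one.

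\begin{proposition}[{\cite[Corollary 2.11]{AH}}]\label{p.AH}
Suppose $(\cL_k(t)-t^2)_{k\in\N,t\in\R}$ has the Brownian Gibbs property. Suppose that for each $\delta>0$ there is $C$ with $\P(|\cL_1(t)|>\delta|t|+C)\le\delta$ for all $t$. Then $\cL$ has the law of $\cA+\mathfrak c$, for a real random variable $\mathfrak c$ independent of $\cA$.
\end{proposition}

\subsection{The surfaces}

Fix an even convex function $V:\Z\to\R$ with $V(0)=0$ and $V(1)=1$, so that $V(j)\ge|j|$. The SOS model is $V(j)=|j|$ and the discrete Gaussian model is $V(j)=j^2$. Throughout, $\beta\ge\beta_0$, where $\beta_0$ is a large absolute constant.

For $N\ge0$, let $\Omega_N$ be the set of functions $\phi:\{0,\dots,W\}\times\Z/m\Z\to\Z$ with $\phi(0,\cdot)=N$ and $\phi(W,\cdot)=0$. Set
\[
w(\phi)=\exp\Big(-\beta\sum_{u\sim v}V(\phi(u)-\phi(v))-\eps\sum_{0<x<W}\sum_t\phi(x,t)\Big),\qquad Z_N[f]=\sum_{\phi\in\Omega_N}f(\phi)w(\phi),
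\]
and $Z_N=Z_N[1]$. We suppress the length $m$ of this cylinder.

We have $Z_N=\operatorname{Tr}\mathsf T_N^m$ for the row-to-row transfer matrix
\[
\mathsf T_N(\eta,\eta')=\exp\Big(-\tfrac12U(\eta)-\beta\sum_xV(\eta_x-\eta'_x)-\tfrac12U(\eta')\Big),
\]
where $U(\eta)=\sum_{x=0}^{W-1}\big(\beta V(\eta_x-\eta_{x+1})+\eps x(\eta_x-\eta_{x+1})\big)$. This matrix is symmetric, Hilbert--Schmidt, and has positive entries. Its norm $\lambda_N$ is therefore a simple eigenvalue with a positive eigenvector. Since $U\ge\beta N$ and $\log\sum_je^{-\beta|j|}\le3e^{-\beta}$,
\begin{equation}\label{e.crude}
\lambda_N\le\exp(-\beta N+3e^{-\beta}W),\qquad Z_N\le C_W\lambda_N^m .
\end{equation}
As $m\to\infty$, the measures $w/Z_N$ converge to a law $\P_N$ on the infinite strip. Under $\P_N$ the rows form a stationary irreducible Markov chain.

For $1\le k\le N$, define $L_k(t)$ as in the introduction and interpolate linearly in $t$. Then $L_1\ge L_2\ge\cdots$. We set $L_0=\infty$, and $L_k=0$ for $k>N$.

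\begin{definition}
The pair $(N,\mu)$ is \emph{admissible} if $e^{\mu N'}\lambda_{N'}\le e^{\mu N}\lambda_N$ for all $N'\ge0$.
\end{definition}

By Lemma~\ref{l.peel} below, $\mu_N=\log(\lambda_{N-1}/\lambda_N)$ is nondecreasing in $N$. So $(N,\mu_N)$ is admissible for every $N\ge1$.

\subsection{An explanation of the scalings}

In Section~\ref{s.pieces} we associate a random walk to a single step at zero field. Its free energy and variance per row are constants $\tau$ and $\chi>0$ depending on $\beta$ and $V$, with
\begin{equation}\label{e.tau}
\tau=\beta-2e^{-\beta}+O(e^{-3\beta/2}).
\end{equation}
Set $\ell=(\chi W/2)^{1/3}$ and $\nu=W/\ell$. Then $\chi\nu=2\ell^2$ and $\eps\ell\nu=1$. So, with space measured in units of $\ell$ and time in units of $\nu$, a step has diffusion rate two and the volume penalty becomes $\exp(-\int B)$. Given an admissible pair and a path $X$, define
\[
x_*=(\mu-\tau)W,\qquad \widehat X(t)=\ell^{-1}\big(X(\nu t)-x_*\big).
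\]

\subsection{Main results}

Convergence of line ensembles means weak convergence in $\mathcal C(\N\times\R,\R)$, with the topology of uniform convergence on compact sets.

\begin{theorem}[Prescribed chemical potential]\label{t.mu}
Let $(N,\mu)$ be admissible pairs, depending on $W$, such that $\mu-\tau\to\xi\in(0,\frac12]$. Then, under $\P_N$, $(\widehat L_k)_{k\in\N}$ converges to $\cA$ as $W\to\infty$.
\end{theorem}

\begin{theorem}[Prescribed slope]\label{t.main}
Let $N=\lfloor\rho W\rfloor$, where $\rho\in(0,\frac18]$, or $\rho\in(0,\infty)$ for the SOS model. Take $\mu=\mu_N$. Then $cW\le x_*\le W/2$ for all large $W$, and $(\widehat L_k)_{k\in\N}$ converges to $\cA$ as $W\to\infty$.
\end{theorem}

Theorem~\ref{t.sample} follows with $\sigma=(\chi/2)^{1/3}$.

\begin{remark}
The number of $k$ with $L_k(0)>x_*-M\ell$ thus converges to the number of Airy points above $-M$. The latter is $(\frac2{3\pi}+o(1))M^{3/2}$ in probability as $M\to\infty$ \cite{Sos}. This is the Pokrovsky--Talapov exponent $3/2$ at the onset of the rounded region.
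\end{remark}

\section{Two inequalities, walls, and the effective random walk}\label{s.tools}

\subsection{Reflection and splitting}

Let $F\ge0$ be a bounded function of the heights in a slab of length $n$. Take $m=2Jn$ and divide the cylinder into $2J$ slabs. Let $F^{\mathrm{per}}$ be the product over these slabs of $F$ and its time reflection, used alternately. The following is the chessboard estimate \cite{FILS} in our setting.

\begin{lemma}\label{l.reflect}
We have $(\E_NF)^{2J}\lambda_N^m\le Z_N[F^{\mathrm{per}}]$.
\end{lemma}

\begin{proof}
Let $K(\eta_0,\eta_n)=\sum_{\eta_1,\dots,\eta_{n-1}}F\prod_t\mathsf T_N(\eta_t,\eta_{t+1})$, and let $e$ be the positive unit eigenvector of $\mathsf T_N$. Then $\lambda_N^n\E_NF=\langle e,Ke\rangle\le\|K\|$, and $\|K\|^{2J}\le\operatorname{Tr}(KK^*)^J=Z_N[F^{\mathrm{per}}]$.
\end{proof}

Let $k\le N$. Given $\phi_0=\phi\in\Omega_N$ and $\zeta_1,\dots,\zeta_k\in\Omega_0$, define
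\begin{equation}\label{e.split}
\phi_j=\phi_{j-1}\vee(j+\zeta_j),\qquad \psi_j=\big(\phi_{j-1}\wedge(j+\zeta_j)\big)-(j-1).
\end{equation}
Then $\phi_j-j\in\Omega_{N-j}$ and $\psi_j\in\Omega_1$.

\begin{lemma}\label{l.peel}
We have $\lambda_{N+1}\lambda_{N-1}\le\lambda_N^2$. Moreover, let $f,g\ge0$ be bounded and let $h_1,\dots,h_k$ be bounded below by a positive constant. If $f(\phi)\prod_jg(\zeta_j)\le\prod_jh_j(\psi_j)$ for all $\phi,\zeta_1,\dots,\zeta_k$, then
\[
Z_N[f]\,Z_0[g]^k\le Z_{N-k}\prod_{j=1}^kZ_1[h_j].
\]
\end{lemma}

\begin{proof}
The four functions theorem \cite{AD} states the following for nonnegative functions on a finite distributive lattice. If $f_1(a)f_2(b)\le f_3(a\vee b)f_4(a\wedge b)$ for all $a,b$, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$. It extends to integer-valued height functions by monotone convergence. By convexity of $V$, we have $w(a)w(b)\le w(a\vee b)w(a\wedge b)$.

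Apply this to surfaces with boundary values $(N+1,0)$ and $(N,1)$. Their maximum and minimum have boundary values $(N+1,1)$ and $(N,0)$. Vertical shifts contribute the same constant factor to both sides, so $Z_{N+1}Z_{N-1}\le Z_N^2$. Letting $m\to\infty$ gives the first claim.

For the second, let $f_j(\phi')$ be the supremum of $f(\phi)\prod_{i\le j}g(\zeta_i)/h_i(\psi_i)$ over all choices with $\phi_j=\phi'$, and zero if there are none. Then $f_0=f$, $f_k\le1$, and $f_{j-1}(\phi_{j-1})g(\zeta_j)\le f_j(\phi_j)h_j(\psi_j)$. Apply the four functions theorem $k$ times.
\end{proof}

\subsection{Contours and walls}

Let $\G$ be the dual graph, with vertices $(x+\frac12,t+\frac12)$ for $0\le x<W$. Along each dual edge we send a current equal to the height difference across it, with the higher site on the left. This identifies $\Omega_N$ with the divergence-free integer currents on $\G$ whose flux through each row is $N$. The edge separating $(x,t)$ from $(x+1,t)$ is said to be \emph{in row $t$ at position $x$}. For a current $\omega$, set
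\[
\|\omega\|=\sum_e|\omega_e|,\qquad w(\omega)=\exp\Big(-\beta\sum_eV(\omega_e)-\eps A(\omega)\Big),
\]
where $A(\omega)$ is the sum, over edges in rows, of position times forward current. This agrees with $w(\phi)$, and $\eps|A(\omega)|\le\|\omega\|$. We decompose currents in two ways.

\subsubsection{Contours}
The boundary of $\{\phi\ge k\}$ splits into directed \emph{level $k$ contours}. At a vertex of degree four, we pair the edges so as to separate the two sites where $\phi\ge k$. Subtracting contours of total length $L$ from the current multiplies its weight by at least $e^{(\beta-1)L}$.

Under $\P_N$, monotone rows occur at arbitrarily large positive and negative times. Hence there is exactly one infinite contour $\Gamma_k$ at each level $1\le k\le N$, and all other contours are closed. The largest position of $\Gamma_k$ in row $t$ is $L_k(t)$.

\subsubsection{Walls}
A \emph{wall} is a nonzero divergence-free current with connected support, and its \emph{size} is $\|\omega\|$. Every current is uniquely a sum of vertex-disjoint walls, and its weight is the product of their weights. At most $C^j$ walls of size $j$ contain a given vertex, for an absolute constant $C$. We write $\bw$ for the union of the walls with nonzero flux.

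A wall with zero flux defines a height function vanishing on both boundaries. It \emph{covers} the sites where that function is nonzero. These sites lie within distance $\|\omega\|$ of the wall, in at most $\|\omega\|$ consecutive rows and columns. The same terminology applies to closed contours.

\subsubsection{Sparse families}
Consider a random multiset of walls or connected vertex sets, the size of a set being its cardinality. Call it \emph{sparse} if it contains any given multiset of total size $s$ with probability at most $e^{-2\beta s/3}$. By subtraction, the closed contours are sparse under $\P_N$. On the cylinder, the zero-flux walls are sparse conditionally on $\bw$.

For a finite set $\Lambda$ of sites or dual vertices, let $\mathsf S(\Lambda)$ be the total size of those members whose distance from $\Lambda$ is at most their size. Summing over multisets gives
\[
\E e^{\beta\mathsf S(\Lambda)/2}\le\prod_{j\ge1}(1-e^{-\beta j/6})^{-|\Lambda|C^j}\le e^{|\Lambda|}.
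\]
Thus every sparse family satisfies
\begin{equation}\label{e.sparse}
\P(\mathsf S(\Lambda)\ge y)\le e^{|\Lambda|-\beta y/2}.
\end{equation}

\subsection{The effective random walk}\label{s.pieces}

The constructions in this subsection follow \cite{DKS,IST}.

\subsubsection{Decorations}
Let $\Xi(\Lambda)$ be the partition function of disjoint zero-flux walls inside $\Lambda\subseteq\G$, and let $b=3\beta/4$. These walls have weights at most $e^{-(\beta-1)\|\omega\|}$. The Koteck\'y--Preiss cluster expansion \cite{KP} therefore gives
\[
\log\Xi(\Lambda)=\sum_{D\subseteq\Lambda}\Phi_\eps(D),\qquad|\Phi_\eps(D)|\le\tfrac12e^{-b|D|}.
\]
Here $D$ ranges over connected sets of at least four dual vertices, and $\Phi_\eps(D)$ is translation invariant. A zero-flux wall in $D$ has $|A(\omega)|\le|D|\,\|\omega\|$. So $\Phi_z(D)$ is analytic, with the same bound, for complex $|z|\le1/|D|$. By the Schwarz lemma,
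\begin{equation}\label{e.field}
|\Phi_\eps(D)-\Phi_0(D)|\le\eps|D|e^{-b|D|}.
\end{equation}

For $D$ meeting a vertex set $S$, put $\Phi^+(D,S)=|D\cap S|e^{-b|D|}-\Phi_\eps(D)\one_{D\subseteq\G}$. This lies between $\frac12e^{-b|D|}$ and $2|D|e^{-b|D|}$. Let $c_0=\sum_{D\ni v}e^{-b|D|}=O(e^{-3\beta})$. Then
\begin{equation}\label{e.decorate}
\frac{\Xi(\G\setminus S)}{\Xi(\G)}=e^{-c_0|S|}\sum_{\cC}\prod_{D\in\cC}\big(e^{\Phi^+(D,S)}-1\big),
\end{equation}
where $\cC$ ranges over finite collections of sets meeting $S$. We call these sets \emph{decorations}.

Taking $S$ to be the vertex set of $\bw$ defines a joint law of $(\bw,\cC)$. Given $\bw$, each $D$ is present independently with probability $1-e^{-\Phi^+(D,S)}$. Zero-flux walls have exponential tails uniformly in $m$, so membership in $\bw$ is determined locally up to a small error. The ratios of weights given by \eqref{e.decorate} for local changes of $(\bw,\cC)$ therefore remain valid on the strip, where $\bw$ is the union of the infinite walls. There we sample $\cC$ independently of $\phi$ given $\bw$. The closed contours and decorations together then form a sparse family.

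\subsubsection{Pieces}
Consider a decorated wall of flux one. A \emph{cut} is a row in which the wall has exactly one edge, and which no decoration crosses. The part from one cut edge up to, but not including, the next is a \emph{piece} $\pi$. It has a duration $\theta\ge1$, a displacement $\Delta\in\Z$, and a size $s$, which is its total absolute current plus the sizes of its decorations.

At zero field and without boundaries, \eqref{e.decorate} shows that the weight of the decorated wall is a product over its pieces of
\[
q(\pi)=\exp\Big(-\beta\sum_{e\in\pi}V(\omega_e)-c_0|S_\pi|\Big)\prod_{D\in\pi}\big(e^{\Phi^+(D,S_\pi)}-1\big),
\]
where $S_\pi$ is the set of wall vertices in $\pi$. Pieces can be concatenated freely, and we call a concatenation a \emph{chain}.

A row that is not a cut carries at least three units of current or is crossed by a decoration. Hence $j=s-\theta$ satisfies $j\ge\theta-1$, so $s\le2j+1$. There are at most $C^s$ pieces of size $s$, and therefore
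\begin{equation}\label{e.excess}
\sum_{\pi:\,s-\theta=j}q(\pi)e^{\beta\theta}\le(Ce^{-b})^j,\qquad j\ge1,
\end{equation}
with $C$ absolute. The straight piece, with $j=0$, has weight $e^{-\beta-c_0}$. The two pieces with $j=1$ have $(\theta,\Delta)=(1,\pm1)$ and weight $e^{-2\beta-2c_0}$.

It follows that there is a unique $\tau$ for which $\Q(\pi)=q(\pi)e^{\tau\theta}$ is a probability measure, and that \eqref{e.tau} holds. Also $\Q[e^{\beta s/4}]<\infty$, and $\Q$ is symmetric under $\Delta\mapsto-\Delta$. We set $\chi=\Q[\Delta^2]/\Q[\theta]$.

For a chain, let $\gamma(t)$ be the position of the first cut edge at or after row $t$. If the pieces are independent with law $\Q$, then the increments of $\widehat\gamma$ converge to those of $B$, by Donsker's theorem.

\begin{lemma}\label{l.step}
Let $m\ge W$, and let $\omega$ be a wall of flux one inside $\Lambda\subseteq\G$. Then $w(\omega)\Xi(\Lambda\setminus\omega)/\Xi(\Lambda)$ is a sum of nonnegative terms indexed by the collections of decorations of $\omega$. A term with at least one cut equals
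\[
e^{-\mu m}\exp\Big(-\eps\sum_t(\gamma(t)-x_*)+R\Big)\prod_\pi\Q(\pi),\qquad
|R|\le3\eps\sum_\pi s\min(s,W)+\sum_{\substack{D\cap\omega\ne\emptyset\\ D\not\subseteq\Lambda}}e^{-b|D|}.
\]
The terms without a cut, summed over all $\omega$, total at most $e^{-3\beta m/2}$.
\end{lemma}

\begin{proof}
In $\log(\Xi(\Lambda\setminus\omega)/\Xi(\Lambda))$, replace $\Phi_\eps$ by $\Phi_0$ and drop the condition $D\subseteq\Lambda$. Then expand as in \eqref{e.decorate}, using the planar value of $c_0$. Dropping the condition gives the last sum in the bound on $R$. The other two changes cost at most $2\eps\|\omega\|$, by \eqref{e.field} and because $m\ge W$. The flux is one, so $|A(\omega)-\sum_t\gamma(t)|\le\sum_\pi s\min(s,W)$. Since $\tau+\eps x_*=\mu$, the formula follows.

Without a cut the size exceeds $m$ by some $j\ge m$. As in \eqref{e.excess}, the total is then at most $We^{-\beta m}\sum_{j\ge m}(Ce^{-b})^j$.
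\end{proof}

\section{Convergence to the Airy line ensemble}\label{s.conv}

Except in Section~\ref{s.slope}, we work from now on under the hypotheses of Theorem~\ref{t.mu}.

\subsection{Ingredients}

We need a version of $L_k(t)$ that depends only on row $t$ and is stable under \eqref{e.split}. For $k\le N$, let $X_k(t)$ be the largest maximizer of
\[
x\mapsto\sum_{y=1}^x\big(\one_{\phi(y,t)\ge k}-\tfrac12\big),\qquad 0\le x<W,
\]
and set $X_k=0$ for $k>N$. Call a set $E$ of dual edges \emph{vacant} if every connected set of $r$ dual edges contains at most $r/3$ edges of $E$ with nonzero current.

\begin{proposition}[Regularity]\label{p.reg}
Fix $k$. With probability $1-o(1)$, the following hold for all $j\le k$.
\begin{enumerate}
\item We have $|X_j(t)-L_j(t)|\le5r$ for $|t|\le W$.
\item The set of edges with midpoints in $\{|t|\le W,\ L_j(t)+5r<x<L_{j-1}(t)-5r\}$ is vacant.
\end{enumerate}
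\end{proposition}

Fix $T>0$, let $n=2\lceil T\nu\rceil$, and consider the slab $|t|\le n/2$. Let $v:\R\to[0,1]$ be Lipschitz, equal to $0$ on $[\xi/2,3/4]$, and equal to $1$ outside $(\xi/4,7/8)$. For a function $\Theta\ge0$ on $\mathcal C([-T,T],\R)$ and a path $X$ on the slab, set
\[
\Psi_\Theta(X)=e^{\eps n\,u(\max X)}\,\Theta(\widehat X),\qquad u(x)=x-x_*-\tfrac1{10}Wv(x/W).
\]
Near $x_*$, the exponent is $(2T+o(1))\max\widehat X$. The term with $v$ will offset a possible attraction of a step to the sides of the strip. Writing $\E_x$ for the law of $B$ on $[-T,T]$ with $B(-T)=x$, set
\[
a(\Theta)=\max_\pm\,\sup_{x\in\R}\,\E_x\Big[e^{\int_{-T}^T(\max B-B(t))\,dt}\,\Theta\big(B(\pm\,\cdot)\big)\Big].
\]

\begin{proposition}[Removing steps]\label{p.remove}
Fix $k$, and suppose $N\ge k$ for all large $W$. For bounded Lipschitz functions $\Theta_1,\dots,\Theta_k\ge0$,
\[
\limsup_{W\to\infty}\E_N\prod_{j=1}^k\Psi_{\Theta_j}(X_j)\le\prod_{j=1}^ka(\Theta_j).
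\]
\end{proposition}

A \emph{tube} is a set $\cO=\{(x,t):f(t)<x<g(t)\}$, where $f<g$ are continuous functions on a compact interval. We identify it with the set of dual edges whose rescaled midpoints lie in it. For tubes over $[-T,T]$, we extend $f$ and $g$ by constants to the whole slab. Fix nondegenerate compact intervals $I,I'$, and for a region $\cO$ over $[-T,T]$ set
\[
G(\cO)=\min\Big\{\inf_{x\in I}\E_x\big[e^{-\int B};\,B\subset\cO,\ B(T)\in I'\big],\ \inf_{y\in I'}\E_y\big[e^{-\int B};\,B(-\,\cdot)\subset\cO,\ B(T)\in I\big]\Big\}.
\]

\begin{proposition}[Adding a step]\label{p.add}
There is a constant $C_1=C_1(\beta,V)$ such that, for all $T,I,I'$ and all tubes $\cO_1,\dots,\cO_p$ over $[-T,T]$,
\[
\limsup_{W\to\infty}\E_N\Big[\max_{i\le p}G(\cO_i)\one_{\cO_i\text{ is vacant}}\Big]\le C_1 .
\]
\end{proposition}

Let $\mathbb W$ denote the law of $B$ on a compact interval, with its starting point distributed according to Lebesgue measure.

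\begin{proposition}[Gibbs property]\label{p.gibbs}
Let $\cL$ be a subsequential limit of $(\widehat L_k)_k$. Suppose that, for each $k$ and on each compact interval, the law of $(\cL_1,\dots,\cL_k)$ is absolutely continuous with respect to $\mathbb W^{\otimes k}$. Then $\cL$ has the tilted Gibbs property.
\end{proposition}

Finally, for a continuous function $g$ on $[-T,T]$, define $K_g(x,y)\,dy=\E_x[e^{-\int B};\,B>g,\ B(T)\in dy]$. The following is proved in Appendix~\ref{s.airy}.

\begin{lemma}\label{l.airy}
For every $T>0$, we have $\E\iint_{\R^2}K_{\cA_1}(x,y)\,dx\,dy\ge1/(2T)$.
\end{lemma}

\subsection{Proof of Theorem~\ref{t.mu}}

\subsubsection{Tightness}
We show by induction on $k$ that $N\ge k$ for large $W$ and that $\widehat L_k$ is tight. Assume this for all smaller indices. By Proposition~\ref{p.reg}, we may pass freely between $\widehat L_j$ and $\widehat X_j$.

Apply Proposition~\ref{p.add} with $T=1$, the tube $\cO=(-M-3,-M)\times[-1,1]$, and $I=I'=[-M-2,-M-1]$. Here $G(\cO)\ge ce^{2M}$, so $\cO$ is vacant with probability at most $Ce^{-2M}+o(1)$. By Proposition~\ref{p.reg}, outside an event of probability $o(1)$, it is vacant whenever $\widehat L_{k-1}>-M+1$ and $\widehat L_k<-M-4$ on $[-2,2]$. By the induction hypothesis, $\max_{[-2,2]}\widehat L_k$ is therefore bounded below in probability. In particular, $N\ge k$ for large $W$.

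Now fix $T\ge2$. If $\max\widehat X_j\ge-M$, then
\[
\eps n\,u(\max X_j)\ge\min\big((2T+o(1))\max\widehat X_j,\ n/8\big).
\]
Proposition~\ref{p.remove} with all $\Theta_j=1$ thus shows that $\max_{[-T,T]}\widehat L_k$ is bounded above in probability. Next take $\Theta_j=1$ for $j<k$ and
\[
\Theta_k(f)=\min\Big(1,\sup_{|t-t'|\le\delta}|f(t)-f(t')|\Big).
\]
Since $a(\Theta_k)\to0$ as $\delta\to0$, the modulus of continuity of $\widehat L_k$ is small in probability. This proves tightness.

\subsubsection{Subsequential limits}
Let $\cL$ be a subsequential limit. It is stationary, and Fatou's lemma gives
\begin{equation}\label{e.Rlimit}
\E\prod_{j=1}^ke^{2T\max_{[-T,T]}\cL_j}\,\Theta_j(\cL_j)\le\prod_{j=1}^ka(\Theta_j).
\end{equation}
Suppose $\Theta$ depends only on the path on $[1-T,T-1]$. Bound the exponent in $a(\Theta)$ by $2T\osc B$, and integrate out the first and last unit of time. This gives $a(\Theta)\le C\int e^{2T\osc f}\Theta(f)\,\mathbb W(df)$, and the measure on the right is finite on bounded sets.

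So \eqref{e.Rlimit} compares two measures on products of Lipschitz functions with bounded support. The comparison extends to products of closed sets, then to products of Borel sets, and then to all Borel sets. Hence Proposition~\ref{p.gibbs} applies. By stationarity and Proposition~\ref{p.AH}, $\cL$ has the law of $\cA+\mathfrak c$ with $\mathfrak c$ independent of $\cA$.

\subsubsection{The shift is nonpositive}
Take $k=1$ and $\Theta(f)=e^{2T(f(0)-\max f)}$ in \eqref{e.Rlimit}. This gives
\[
\E e^{2T\cL_1(0)}\le\E e^{\int_{-T}^T(B(0)-B(t))\,dt}=e^{2T^3/3}.
\]
By \eqref{e.tails} with $s=T^2$, we have $\E e^{2T\cA_1(0)}\ge cT^{-3}e^{2T^3/3}$. So $\E e^{2T\mathfrak c}\le CT^3$ for all $T\ge1$, and $\mathfrak c\le0$ almost surely.

\subsubsection{The shift is nonnegative}
By Proposition~\ref{p.reg}, a tube lying at positive distance above $\widehat L_1$ is vacant outside an event of probability $o(1)$. Apply Proposition~\ref{p.add} to increasing finite families of tubes with rational polygonal sides. The expectations defining $G$ are lower semicontinuous in the starting point, so their infima over $I$ and $I'$ converge along increasing tubes. We obtain
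\[
\E\,G(\{x>\cL_1(t)\})\le C_1 .
\]

Let $T$ be large, $|x|,|y|\le2T^3$, $I=[x,x+T^{-2}]$ and $I'=[y,y+T^{-2}]$. The kernel $K_g(x,y)$ is the heat kernel times an expectation over a Brownian bridge. Raising that bridge by an affine function shows that $K_g\ge cK_g(x,y)$ on $I\times I'$, with $c$ absolute. Hence $\E K_{\cL_1}(x,y)\le CT^2$, with $C$ independent of $T$.

Suppose $p=\P(\mathfrak c\le-\delta)>0$ for some $\delta>0$. The kernel $K_g$ decreases in $g$, and $K_{g-\delta}(x-\delta,y-\delta)=e^{2T\delta}K_g(x,y)$. Therefore
\[
\E\iint_{|x|,|y|\le T^3}K_{\cA_1}(x,y)\,dx\,dy\le Cp^{-1}T^8e^{-2T\delta}.
\]
For the remaining $x,y$, keep only the constraints at the two endpoints. With $F$ the distribution function of $\cA_1(0)$, this gives
\[
\E K_{\cA_1}(x,y)\le\sqrt{F(x)F(y)}\,e^{-T(x+y)+2T^3/3}.
\]
By \eqref{e.tails}, these $x,y$ contribute at most $e^{-T^4/2}$ for large $T$. The two bounds contradict Lemma~\ref{l.airy}. Hence $\mathfrak c=0$, which proves Theorem~\ref{t.mu}. \qed

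\subsection{Proof of Theorem~\ref{t.main}}\label{s.slope}

By Theorem~\ref{t.mu}, applied along subsequences, it suffices to show $\tau+c\le\mu_N\le\tau+\frac12$.

For the SOS model, raising the left boundary by one shows that $\mathsf T_N\ge e^{-\beta}\mathsf T_{N-1}$ entrywise. So $\mu_N\le\beta\le\tau+\frac12$. For general $V$, let $M=\lceil W/8\rceil\ge N$. Straight steps at positions $0,\dots,2M-1$ give $\lambda_{2M}\ge e^{-2\beta M-2\eps M^2}$. With \eqref{e.crude} and \eqref{e.tau},
\[
\mu_N\le M^{-1}\log(\lambda_M/\lambda_{2M})\le\beta+2\eps M+24e^{-\beta}\le\tau+\tfrac12 .
\]

For the lower bound, fix $0<\xi<\min(\rho/10,e^{-\beta}/2)$ and put $\mu=\tau+\xi$. Then $\beta-\mu\ge e^{-\beta}$, so by \eqref{e.crude} there is an $N'$ with $(N',\mu)$ admissible. Take a slab of length $n=\lceil\nu\rceil$. By Theorem~\ref{t.mu} and Proposition~\ref{p.reg}, its edges with $x>2\xi W$ form a vacant set with $\P_{N'}$-probability at least $\frac12$.

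Suppose this event occurs in every slab of the cylinder. A connected set of $r$ edges meets at most two slabs, so $\bw$ lies in the strip of width $W'=\lceil3\xi W\rceil$. Drop the condition that the walls inside this strip are disjoint from the other walls. The total weight is then at most $Z_0$ times the partition function with $N'$ steps in width $W'$, to which the first bound of \eqref{e.crude} also applies. Lemma~\ref{l.reflect} and admissibility give
\[
2^{-1/n}\lambda_{N'}\le e^{-\beta N'+3e^{-\beta}W'}\lambda_0\le e^{-(\beta-\mu)N'+3e^{-\beta}W'}\lambda_{N'}.
\]
So $N'\le10\xi W<N$ for large $W$. Hence $\mu_N\ge\mu_{N'+1}\ge\tau+\xi$. \qed

\section{Regularity of level lines}\label{s.reg}

In this section, $\mathsf S$ refers to the sparse family of closed contours and decorations.

\begin{lemma}\label{l.good}
Fix $k$. With probability $1-o(1)$, the following hold.
\begin{enumerate}
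\item For each $j\le\min(k,N)$, only one maximal subpath of $\Gamma_j$ within $\{|t|\le3W\}$ meets $\{|t|\le2W\}$. Along it, time advances by at least $0.7r$ over any $r$ consecutive edges.
\item We have $\mathsf S(\Lambda)\le|\Lambda|/100$ for every connected set $\Lambda$ of at least $r$ sites or dual vertices that meets $[0,W]\times[-2W,2W]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) follows from \eqref{e.sparse} and a union bound over connected sets.

For (1), take a slab of length $n'=\lfloor0.9r\rfloor$. Consider the subpaths of level $j$ contours that lie strictly inside it and have at least $r/2$ edges. Let $\mathsf F$ be the event that these contain at least $r$ distinct edges in total.

Suppose $\mathsf F$ occurs in every slab of the cylinder. Subtract all level $j$ contours of length at least $r/2$. These include all winding ones, so their total flux is one and the result lies in $\Omega_{N-1}$. Their total length $L$ is at least $m/0.9$. The sum of $e^{-2L}$ over all families of such contours is at most
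\[
\exp\Big(4Wm\sum_{i\ge r/2}3^ie^{-2i}\Big)\le e^m .
\]
Hence $Z_N[\one_{\mathsf F}^{\mathrm{per}}]\le e^{m-(\beta-3)m/0.9}Z_{N-1}$. Admissibility gives $\lambda_{N-1}\le e^{\mu}\lambda_N\le e^{\beta+1}\lambda_N$. By Lemma~\ref{l.reflect}, $\P_N(\mathsf F)\le e^{-r}$.

So we may assume that $\mathsf F$ fails for every slab within $\{|t|\le4W\}$. Then each subpath of $r$ edges spans at least $0.9r-3$ rows. Its net time displacement is thus at least $0.7r$ in absolute value. This displacement changes by at most two when the subpath is moved along by one edge, so its sign is constant.

Every maximal subpath as in (1) therefore crosses the whole region. There is only one, since two crossings of a slab would imply $\mathsf F$. It runs forward because $\Gamma_j$ has flux one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.reg}]
Work on the event in Lemma~\ref{l.good}. By (1), all edges of $\Gamma_j$ in or between rows $t$ and $t+1$ are within distance $2r$ of each other. At a site not covered by a closed contour, $\phi\ge j$ holds exactly when the site is to the left of $\Gamma_j$.

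Let $d=|X_j(t)-L_j(t)|$, and suppose $d\ge r$. By the definition of $X_j$, at least half of the sites between $X_j(t)$ and $L_j(t)$ have $\one_{\phi\ge j}\ne\one_{x\le L_j(t)}$. By (2), at most $2r+d/100$ do. So $d\le5r$.

The region in the second claim meets no infinite contour. Its edges with nonzero current thus lie on closed contours, and vacancy follows from (2).
\end{proof}

We also need a bound for the flat surface that improves with the height.

\begin{lemma}\label{l.flat}
Fix $k$ and $T$. Let $\mathsf{Flat}$ be the following event for a surface $\zeta$ on the slab $|t|\le n/2$. For each $j\le k$ and each interval of at least $r$ sites in a row, the fraction of sites with $|\zeta|\ge j$ is at most $p_j=4^{-j}/10$. Then $\P_0(\mathsf{Flat})=1-o(1)$.
\end{lemma}

\begin{proof}
By \eqref{e.sparse}, we may assume that no contour covering a site of the slab is longer than $\sqrt r/5$. Split an interval into arithmetic progressions of spacing $\lceil\sqrt r\rceil$. Each has $M\ge\sqrt r/2$ terms, and no contour covers two of them.

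If $q$ given terms have $|\zeta|\ge j$, then the contours covering them have total size at least $jq$. This has probability at most $e^{q(1-\beta j/2)}$. For $q=\lceil p_jM\rceil$, a union bound gives $\binom Mqe^{q(1-\beta j/2)}\le e^{-p_jM}$. Now sum over progressions, intervals and $j$.
\end{proof}

\section{Removing steps}\label{s.remove}

Here we prove Proposition~\ref{p.remove}. By adding a small constant, we may assume that each $\Theta_j$ is bounded below by a positive number.

\subsection{Reduction to a single step}

Call a path $X$ with values in $\{0,\dots,W-1\}$ \emph{compatible} with $\psi\in\Omega_1$ on a slab if, in each row and for each $d\ge r$,
\begin{itemize}
\item at least $0.4d$ sites of $(X-d,X]$ have $\psi\ge1$, and
\item at least $0.4d$ sites of $(X,X+d]$ have $\psi\le0$,
\end{itemize}
whenever the interval in question lies in $(0,W)$. The path $X_1$ computed from $\psi$ is always compatible. Let $H_\Theta(\psi)$ be the maximum of $\Psi_\Theta(X)$ over compatible $X$.

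\begin{lemma}\label{l.one}
Let $\Theta$ be Lipschitz, bounded, and bounded below by a positive number. Then
\[
Z_1[H_\Theta^{\mathrm{per}}]\le C_W\,m\,e^{-\mu m}\big(a(\Theta)+o(1)\big)^{2J}Z_0 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p.remove}]
In \eqref{e.split}, the sets $\{\psi_j\ge1\}$ and $\{\phi\ge j\}$ differ only within $\{\zeta_j\le-1\}\cup\bigcup_{i<j}\{\zeta_i\ge j-i\}$. If each $\zeta_i$ satisfies $\mathsf{Flat}$, this union has density at most $1/10$ in every row interval of at least $r$ sites. The path $X_j$ computed from $\phi$ is then compatible with $\psi_j$.

So Lemma~\ref{l.peel} applies with $f=(\prod_j\Psi_{\Theta_j}(X_j))^{\mathrm{per}}$, $g=\one_{\mathsf{Flat}}^{\mathrm{per}}$ and $h_j=H_{\Theta_j}^{\mathrm{per}}$. Bound $Z_N[f]$ and $Z_0[g]$ from below by Lemma~\ref{l.reflect}. Bound the right side by Lemma~\ref{l.one}, \eqref{e.crude}, and $\lambda_{N-k}\le e^{k\mu}\lambda_N$. The powers of $\lambda_N$, $\lambda_0$ and $e^\mu$ cancel. Taking the $2J$-th root and letting $J\to\infty$ gives
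\[
\P_0(\mathsf{Flat})^k\,\E_N\prod_j\Psi_{\Theta_j}(X_j)\le\prod_j\big(a(\Theta_j)+o(1)\big).
\]
Lemma~\ref{l.flat} completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{l.one}}

Write $\Psi=\Psi_\Theta$, understood as reflected in alternate slabs. For paths with values in $[0,W]$ and large $W$,
\[
\Psi\le e^{2n},\qquad|\log\Psi(X)-\log\Psi(X')|\le\err(\|X-X'\|_\infty),\qquad\err(d)=\min(Cd/\ell,\,3n).
\]

If $\bw$ consists of more than one wall, its total size is at least $3m$. Such configurations have total weight at most $C_We^{-2\beta m}Z_0$, by the counting in Lemma~\ref{l.good}. Since $\mu\le\beta+1$, we may discard them. So $\bw$ is a single wall $\omega$ of flux one. We expand its weight by Lemma~\ref{l.step} with $\Lambda=\G$, and likewise discard the terms without a cut. Given $\omega$, the zero-flux walls are sampled independently of the decorations.

\subsubsection{Comparing $X$ with the walk}
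In slab $i$, let $s_i$ be the largest size of a piece meeting the slab. Let $d_i$ be the largest length of a row interval in which at least $30\%$ of the sites are covered by zero-flux walls.

The height function of $\omega$ alone equals $\one_{x\le\gamma(t)}$, except within distance $s_i$ of $\gamma(t)$. Suppose $X$ is compatible and $d=|X(t)-\gamma(t)|\ge r$. Then at least $0.4d-s_i$ sites between $X(t)$ and $\gamma(t)$ are covered. Hence $|X-\gamma|\le r+10s_i+d_i$ in the slab, and
\begin{equation}\label{e.Hbound}
H_\Theta\le\Psi(\gamma)\exp\Big(o(1)+\min(s_i,3n)\one_{s_i>r}+\min(d_i,3n)\one_{d_i>r}\Big).
\end{equation}

\subsubsection{Summing over the zero-flux walls}
We claim that, uniformly in $\omega$,
\begin{equation}\label{e.vacuum}
\E\Big[\exp\Big(\sum_i\min(d_i,3n)\one_{d_i>r}\Big)\,\Big|\,\omega\Big]\le(1+o(1))^{J}.
\end{equation}
By the Cauchy--Schwarz inequality, it suffices to treat slabs of one parity, with the exponent doubled. In each such slab with $d_i>r$, choose a row interval $I_i$ that is at least $30\%$ covered and has $\min(d_i,n)\le|I_i|\le2n$. This is possible by subdividing a longest one.

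These intervals are at least $n$ rows apart. So a wall of size $s$ covers at most $\min(s,2n)(1+s/n)\le3s$ of their sites. Thus $\mathsf S(\bigcup I_i)\ge\frac1{10}\sum|I_i|$. For given intervals, this has probability at most $\exp((1-\beta/20)\sum|I_i|)$ by \eqref{e.sparse}. The doubled exponent is at most $6\sum|I_i|$. Summing over the intervals gives at most
\[
\Big(1+(n+1)W\sum_{d>r}e^{(7-\beta/20)d}\Big)^J,
\]
which proves \eqref{e.vacuum}.

\subsubsection{The sides of the strip}
Call a piece \emph{large} if its size $s$ exceeds $r$. Such a piece meets at most $2+s/n$ slabs. It therefore contributes at most $5s$ in total to the terms involving $s_i$ in \eqref{e.Hbound}.

Call a slab \emph{wet} if $\gamma$ comes within $3r^2$ of a side of the strip there. A set $D\not\subseteq\G$ meeting $\omega$ contains a vertex $z$ adjacent to $\G$ from outside, and there are two such vertices per row. So the last sum in Lemma~\ref{l.step} is at most $\frac1{20}\sum_ze^{-\operatorname{dist}(z,\omega)}$. If $\operatorname{dist}(z,\omega)\le r$, then either $z$ lies in a wet slab or it is within $r$ rows of a large piece. The sum is thus at most
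\[
me^{-r}+\tfrac n{10}\#\{\text{wet slabs}\}+\sum_{\pi\text{ large}}s .
\]

In a wet slab with $\osc\gamma<\xi W/8$, we have $v(\max\gamma/W)=1$. The penalty in $u$ then cancels the term $n/10$. If instead $\osc\gamma\ge\xi W/8$, then $n/10\le C\ell^{-1}\osc\gamma$. Hence, in each slab, the product of $\Psi(\gamma)$, the area factor $\exp(-\eps\sum_t(\gamma(t)-x_*))$, and the wetness factor is at most
\[
F_i=\Theta(\widehat\gamma)\exp\Big(\eps\sum_t(\max\gamma-\gamma(t))+C\ell^{-1}\osc\gamma\cdot\one_{\osc\gamma\ge\xi W/8}\Big).
\]
Here the sums run over the first $n$ rows of slab $i$.

\subsubsection{Summing over the pieces}
Set $\mathsf e(\pi)=3\eps s\min(s,W)+7s\one_{s>r}$. Since $\Q[e^{\beta s/4}]<\infty$, we have $\Q[e^{\mathsf e}]=1+O(\eps)$. Let $\Q'$ be the probability measure proportional to $e^{\mathsf e}\Q$. It is symmetric, has uniform exponential tails, and is within $O(\eps)$ of $\Q$ in total variation. The normalization costs $e^{O(\eps m)}=(1+o(1))^J$, because $\eps n\to0$.

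Choose a cut edge, in at most $Wm$ ways, and drop the condition that the chain closes up. Bound the factor from the slab containing that edge by $C_W$. For independent pieces with law $\Q'$ and any starting point, it remains to show
\begin{equation}\label{e.chain}
\E\Big[\prod_{\pi\text{ large}}e^{-s}\prod_iF_i\Big]\le C\big(a(\Theta)+o(1)\big)^{2J},
\end{equation}
where the products run over the other $2J-1$ slabs and the pieces meeting them.

Condition on the chain up to its first cut at or after the start of slab $i$. This determines all earlier $F_{i'}$. Since $n=O(\ell^2)$, Doob's inequality bounds every fixed exponential moment of $\ell^{-1}\osc\gamma$ uniformly for large $W$. So the conditional expectation of $F_i$ is at most a constant $C$. If that cut is within $r$ rows of the start, Donsker's theorem and uniform integrability improve the bound to $a(\Theta)+o(1)$. This is uniform in the position of the cut, because $\Theta$ is bounded and Lipschitz.

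Otherwise the start of the slab lies in a large piece. A large piece accounts for at most $1+s/n$ such slabs, and $(C/a(\Theta))^{1+s/n}\le e^s$. Successive conditioning proves \eqref{e.chain} and the lemma. \qed

\section{Adding a step}\label{s.add}

\begin{proof}[Proof of Proposition~\ref{p.add}]
Discard the tubes with $G(\cO_i)=0$. The two open end sections of each remaining tube then contain $I$ and $I'$, respectively. Let $F$ be the maximum in the statement.

Suppose $F^{\mathrm{per}}(\phi)>0$. In each slab choose a tube attaining the maximum, reflected if the slab is. A connected set of $r$ edges meets at most two slabs. If it lies in the chosen tubes, at most $2r/3$ of its edges carry current. Hence $\bw$ avoids every vertex whose $r$-neighborhood lies in the chosen tubes.

For each $\bw$, fix a sequence of tubes with this avoidance property that maximizes the product of their $G$-values. Call the product $P(\bw)$, and put $P(\bw)=0$ if there is no such sequence. Then
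\[
Z_N[F^{\mathrm{per}}]\le\sum_\bw w(\bw)\,\Xi(\G\setminus\bw)\,P(\bw).
\]

We now insert a chain into these tubes. Require that its pieces have size at most $r$. Require also that every row shared by two slabs is a cut, with rescaled position alternately in $I$ and $I'$. Finally, require that $\widehat\gamma$ stays at distance $\delta$ from the sides of the tubes, for a small fixed $\delta>0$. For large $W$, the resulting wall $\omega$ is at distance at least $r$ from $\bw$ and from the sides of the strip. This also holds near the shared rows, since $I$ or $I'$ lies inside both adjacent tubes there. Lemma~\ref{l.step} with $\Lambda=\G\setminus\bw$ applies, with $|R|\le C\eps r^2m=o(1)J$.

Let $c_1>0$ be the infimum over $j\ge0$ of the probability that independent $\Q$-pieces have a cut after exactly $j$ rows. It is positive by the renewal theorem. Run the chain across a slab until its first cut in the last $r$ rows, and then require a cut in the final row. By Donsker's theorem and compactness of $I$ and $I'$, we can choose $\delta$ so that the following holds for large $W$. From any allowed starting position, the allowed chains across a slab with tube $\cO$ satisfy
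\[
\sum\exp\Big(-\eps\sum_t(\gamma(t)-x_*)\Big)\prod_\pi\Q(\pi)\ge\tfrac12c_1G(\cO).
\]
In the last slab we close the chain using pieces with $\theta=1$ and $|\Delta|\le1$, which has weight at least $c_W$.

A configuration has at most $W$ walls of nonzero flux. So each $\bw\cup\omega$ arises at most $W$ times, and
\[
Z_{N+1}\ge c_W\,e^{-\mu m}\big(\tfrac12c_1-o(1)\big)^{2J}Z_N[F^{\mathrm{per}}].
\]
Now apply Lemma~\ref{l.reflect} and $\lambda_{N+1}\le e^{-\mu}\lambda_N$, and let $J\to\infty$. This gives $\E_NF\le2/c_1+o(1)$.
\end{proof}

\section{Brownian Gibbs property in the limit}\label{s.gibbs}

Here we prove Proposition~\ref{p.gibbs}. The curves of $\cL$ are weakly ordered, so by absolute continuity they are strictly ordered. Fix $k$ and a tube $\cO$ over an interval $[t_1,t_2]$. Let $\cO^+$ be obtained by widening $\cO$ by a fixed positive amount. Let $\mathsf E$ be the event that, on $[t_1,t_2]$, the curve $\cL_k$ lies in $\cO$ while $\cL_{k\pm1}$ avoid the closure of $\cO^+$. By absolute continuity, the boundary of $\mathsf E$ has probability zero.

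\subsection{Cuts of a separated level line}

Let $\mathsf E_W$ be the following event for $(\bw,\cC)$ on the strip. There are rows $t_-\in[\nu t_1,\nu t_1+r^2]$ and $t_+\in[\nu t_2-r^2,\nu t_2]$ such that, between them, the edges of $\bw$ and the decorations meeting $\cO^+$ form a chain. Moreover, this chain carries $\Gamma_k$, its cut edges lie in $\cO$, and its pieces have size at most $r^2$.

\begin{lemma}\label{l.cuts}
Along the subsequence defining $\cL$, the symmetric difference of $\mathsf E_W$ and $\{(\widehat L_j)_j\in\mathsf E\}$ has probability $o(1)$.
\end{lemma}

\begin{proof}
Work on the event of Lemma~\ref{l.good} for $k+1$. Take a subpath of $\Gamma_k$ with $L\ge r$ edges, and repeatedly adjoin the closed contours and decorations that meet the set constructed so far. By Lemma~\ref{l.good}(2), the total size adjoined is at most $L/50$. In the same way, any connected union of closed contours and decorations near $\cO^+$ has diameter less than $r$.

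Suppose the inequalities defining $\mathsf E$ hold for $(\widehat L_j)_j$ with a fixed positive margin, on a slightly larger interval. Then, in $\cO^+$, the pair $(\bw,\cC)$ consists only of $\Gamma_k$ and the objects adjoined to it.

Consider $100r$ consecutive rows. By Lemma~\ref{l.good}(1), all visits of $\Gamma_k$ to within distance $r$ of these rows lie on a subpath with at most $150r$ edges. So at most $25r$ of the rows are crossed by $\Gamma_k$ more than once. At most $3r$ are crossed by adjoined objects. The remaining rows are cuts, and the pieces between them have size $O(r)$. Thus $\mathsf E_W$ holds.

Conversely, $\mathsf E_W$ implies the inequalities defining $\mathsf E$ between rows $t_-$ and $t_+$, up to $o(1)$. The lemma follows from tightness and the fact that $\mathsf E$ has null boundary.
\end{proof}

\subsection{Resampling}

On $\mathsf E_W$, choose $t_-$ minimal and $t_+$ maximal. Condition on these rows, their cut edges, and everything in $(\bw,\cC)$ except the chain between them. This determines $L_j$ for $j\ne k$, and $L_k$ outside $(t_-,t_+)$.

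We may replace the chain by any other with the same end edges and the same restrictions. This changes neither the conditioned data nor the extremality of $t_\pm$. By \eqref{e.decorate} and \eqref{e.field}, the conditional probability of a chain is proportional to
\[
\exp\Big(-\eps\sum_{t_-\le t<t_+}(\gamma(t)-x_*)+O(\eps\nu r^4)\Big)\prod_\pi\Q(\pi),
\]
and $\eps\nu r^4=o(1)$.

The random walk with steps $(\theta,\Delta)$ under $\Q$ has exponential tails, and its steps generate $\Z^2$. Condition it to hit a point with time coordinate of order $\nu$ and space coordinate $O(\ell)$. By the local central limit theorem, it then converges after rescaling to a rate two Brownian bridge; see \cite{GI} for this standard invariance principle. The conditioning has polynomially small probability, so the restriction on piece sizes is negligible. Together with Lemma~\ref{l.cuts}, this shows the following. Given $\mathsf E$, the other curves, and $\cL_k$ outside $(t_1,t_2)$, the curve $\cL_k$ is a tilted Brownian bridge conditioned to lie in $\cO$.

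Finally, condition on everything except finitely many consecutive curves on $(t_1,t_2)$. Their conditional law is concentrated on the convex open set $\mathcal U$ of strictly ordered paths that have the given endpoints and avoid the neighboring curves. Cover $\mathcal U$ by countably many products of tubes, at positive distances from each other and from those curves.

On each such product, the conditional law of each curve given the others is the tilted bridge restricted to its tube. So the joint law there is a constant multiple of the law of independent tilted bridges. Every nonempty open subset of $\mathcal U$ has positive measure under the latter law, and $\mathcal U$ is connected. Hence the constants all agree, which is the tilted Gibbs property. \qed

\appendix

\section{A Brownian path above the Airy process}\label{s.airy}

We deduce Lemma~\ref{l.airy} from an exponential identity of the kind found by Rains \cite{Rai} and Emrah--Janjigian--Sepp\"al\"ainen \cite{EJS}. Let $G_M$ be the top curve of $M$ standard non-intersecting Brownian motions started from the origin. We use three known facts.
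\begin{enumerate}
\item If $S$ is an independent standard Brownian motion with drift $\alpha>0$, then $\sup_{y\ge0}(G_M(y)-S(y))$ is a sum of $M$ independent exponential variables of rate $\alpha$ \cite{OY1,OY2}.
\item The process $P_M(t)=M^{-1/3}(G_M(M+2tM^{2/3})-2M-2tM^{2/3})$ converges weakly to $\cA_1(t)-t^2$, uniformly on compact sets \cite{CH}.
\item For each $\theta>0$, $\sup_M\E e^{-\theta P_M(0)}<\infty$, by the lower tail bound of \cite{LR}.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{l.airy}]
Let $\alpha_\pm=1\pm TM^{-1/3}$. By (1) with drift $\alpha_-$,
\[
\E e^{-(\alpha_+-\alpha_-)\sup(G_M-S)}=(\alpha_-/\alpha_+)^M .
\]
Write $S=\widetilde S+S(M)$. The factor $e^{(\alpha_+-\alpha_-)S(M)}$ has mean $e^{M(\alpha_+^2-\alpha_-^2)/2}$, and it changes the drift on $[0,M]$ to $\alpha_+$. After rescaling, we get
\[
\E\exp\Big(-2T\sup_t\big(P_M(t)-B(t)+2T|t|\big)\Big)=e^{2TM^{2/3}}(\alpha_-/\alpha_+)^M\longrightarrow e^{-2T^3/3},
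\]
where $B$ is two-sided and $B(0)=0$. Restrict the supremum to $[-T,T]$, and pass to the limit using (2) and (3). Writing $e^{-2TY}=2T\int_Y^\infty e^{-2Ty}\,dy$, we obtain
\begin{equation}\label{e.rains}
e^{-2T^3/3}\le2T\int_\R e^{-2Ty}\,\P\big(y+B(t)-2T|t|+t^2>\cA_1(t)\text{ for }|t|\le T\big)\,dy .
\end{equation}

The path $f(t)=y+B(t)-2T|t|+t^2$ has drift $d(t)=2t-2T\operatorname{sgn}t$, which vanishes at $\pm T$. When $y$ has Lebesgue distribution, the density of $f$ with respect to $\mathbb W$ is
\[
\exp\Big(\frac12\int d\,df-\frac14\int d^2\,dt\Big)=\exp\Big(2Tf(0)-\int f\,dt-\frac{2T^3}3\Big).
\]
Substituting in \eqref{e.rains} gives $1\le2T\,\E\int e^{-\int f}\one_{f>\cA_1}\,\mathbb W(df)$, which is the claim.
\end{proof}

\end{document}
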